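\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\mc{\mathcal}
\def\mf{\mathfrak}
\def\vp{\varphi}
\def\ep{\varepsilon}
\def\tr{\operatorname{tr}}
\def\Ric{\operatorname{Ric}}
\def\Ent{\operatorname{Ent}}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\ q.e.d.\par\medskip}

\begin{document}
\title{Uniform K-stability and prescribed scalar curvature on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize, by a uniform K-stability condition, the functions that occur as scalar curvatures in a K\"ahler class when the symplectic form is held fixed. This extends the existence theory for Abreu's equation from toric manifolds to all compact K\"ahler manifolds. It gives a Kazdan--Warner theorem for K\"ahler metrics in every dimension and a convexity theorem for the scalar curvature moment map.
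\end{abstract}

\section{Introduction}

Calabi asked when a K\"ahler class contains a metric of constant scalar curvature (cscK), or an extremal metric. On a toric manifold with polytope $\Delta$ one can ask much more. The scalar curvature can be prescribed to be any function $A$ on $\Delta$, which gives Abreu's equation $\sum\partial_i\partial_ju^{ij}=-A$ (\cite{Ab}, \cite{D2}). Chen, Li and Sheng \cite{CLS} showed that a solution forces $(\Delta,A)$ to be uniformly K-stable, and they conjectured the converse. They also asked for a version of this stability on general K\"ahler manifolds.

The following is now known.
\begin{enumerate}
\item A cscK metric exists if and only if the Mabuchi functional is coercive modulo automorphisms. This is due to Berman--Darvas--Lu \cite{BDL2}, building on \cite{DR}, and to Chen--Cheng \cite{CC}. For extremal metrics see He \cite{He}.
\item Boucksom--Jonsson \cite{BJ}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tr}, after work of C.~Li \cite{Li}, turned this condition into algebraic ones. J.~Liu \cite{Liu} showed that K-polystability is not sufficient.
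\item The conjecture of \cite{CLS} holds \cite{LLS}. More generally, the theory of weighted cscK metrics treats scalar curvatures that are functions of the moment map of a torus action (\cite{AJL}, \cite{DJL}).
\item Certain numerical features of the scalar curvature in a class without a canonical metric have been related to stability. These include the infimum of the Calabi energy (\cite{D3}, \cite{Xia}, \cite{LW}) and the existence of metrics with positive scalar curvature \cite{Sh}.
\end{enumerate}
In the absence of symmetry, the only functions covered by items 1--3 are the constants. Yet Abreu's equation has a meaning on every K\"ahler manifold, since Moser's method identifies all the metrics of a class with one symplectic form.

\begin{problem}\label{problem}
Let $(X,J,\omega)$ be a compact K\"ahler manifold. Which $A\in C^\infty(X)$ are the scalar curvature of a K\"ahler metric in $[\omega]$, after that metric has been identified symplectically with $\omega$?
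\end{problem}

The precise equation is \eqref{main}. In the picture of Fujiki \cite{Fu} and Donaldson \cite{D1}, the problem asks for the image of a complexified orbit under the moment map. The cscK problem asks whether this image contains one particular point.

We solve Problem \ref{problem} in this paper. Write $\bar S$ for the mean scalar curvature of the class. Write $f^*$ for the decreasing rearrangement on $(0,1)$ of a function $f$, taken with respect to the normalized volume of $\omega$. A geodesic ray $\ell$ from $\omega$ has an initial velocity $\dot\ell$, and the Mabuchi functional has a slope $\mc M'(\ell)$ along it. The simplest case of the result is the following.

\begin{theorem}\label{intro}
Suppose that no nontrivial holomorphic vector field on $X$ has a zero, and let $A\in C^\infty(X)$ have mean $\bar S$. Then \eqref{main} has a solution if and only if there is $\lambda>0$ such that
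$$
\mc M'(\ell)+\int_0^1(A^*-\bar S)\,\dot\ell^{\,*}\,dx\ \geq\ \lambda\inf_{c\in\mathbb R}\int_0^1|\dot\ell^{\,*}-c|\,dx
$$
for all finite energy geodesic rays $\ell$ from $\omega$.
\end{theorem}

Theorems \ref{necessity} and \ref{existence} make no assumption on vector fields, and they allow a torus $T$ of symmetries of any dimension. Theorem \ref{intro} is the case of trivial $T$. When $\dim T=\dim_{\mathbb C}X$ we recover the toric statement. For a polarized manifold the condition in Theorem \ref{intro} can be checked on test configurations (Proposition \ref{algebraic}).

Two consequences are proved in \S\ref{consequences}.
\begin{itemize}
\item If $[\omega]$ contains a cscK metric, then \emph{every} smooth function with mean $\bar S$ occurs. So the converse to the Gauss--Bonnet theorem, due to Kazdan and Warner \cite{KW}, holds for K\"ahler metrics on every cscK manifold.
\item In any class, the closure of the set of rearranged scalar curvatures is convex, and the stability inequalities define it. This is an analogue of Kirwan's convexity theorem \cite{Ki}. For an earlier convexity theorem for area-preserving diffeomorphisms see \cite{BFR}.
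\end{itemize}

The proof adds to the Mabuchi functional a Finsler distance determined by $A$. Actions of this kind were studied by Lempert \cite{Le}. The sum is not known to be differentiable, and we do not minimize it. Instead we let the rearrangement of $A$ on the right side of the equation depend on the unknown metric, so that it is almost aligned with the geodesic joining that metric to a base point. The convexity theorem of Berman--Berndtsson \cite{BB} then bounds the entropy. The estimates of Chen--Cheng \cite{CC} and degree theory give a solution. For this the rearrangement must vary continuously, so we prove a version with parameters of Katok's approximation lemma \cite{Ka}. Composing the prescribed function with a diffeomorphism is an idea of Kazdan and Warner. Necessity comes from a second, local, fixed point argument.

\begin{remark}\rm
(i) We do not treat the equation $S(\omega_\vp)=A$ in fixed complex coordinates. That is a different problem, which on the sphere is Nirenberg's. (ii) Proposition \ref{algebraic} uses the preprint \cite{Tr}. All the other statements rest on published results only.
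\end{remark}

\section{A variational problem}\label{variational}

\subsection{The equation}

Let $(X,J,\omega)$ be a compact connected K\"ahler manifold of dimension $n$. Let $T$ be a compact torus, possibly trivial, acting effectively by Hamiltonian isometries. \emph{All functions on $X$ are assumed $T$-invariant.} Let $\mc H$ be the set of smooth $\vp$ with $\omega_\vp=\omega+i\partial\bar\partial\vp>0$. Let $\mc H^3$ be the corresponding open subset of $C^3$. Put
$$
\nu_\vp=\omega_\vp^n\Big/\int_X\omega^n,\qquad \nu=\nu_0,\qquad \Delta_\vp=\tr_\vp i\partial\bar\partial,\qquad S(\omega_\vp)=\tr_\vp\Ric(\omega_\vp).
$$
Let $\mu$ be the moment map with $\int\mu\,d\nu=0$, and let $\mf a$ be the space of affine functions of $\mu$. Let $\mc G$ be the group of $T$-equivariant symplectomorphisms of $\omega$ that are isotopic to the identity through such maps. Its elements preserve $\nu$ and $\mu$.

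For a smooth path $\vp_t$ in $\mc H$, the \emph{Moser flow} $\Psi_t$ is the flow of $-\frac12\operatorname{grad}_{\omega_{\vp_t}}\dot\vp_t$. It commutes with $T$ and satisfies
\begin{equation}\label{moser}
\Psi_t^*\omega_{\vp_t}=\omega_{\vp_0},\qquad
\frac d{dt}(\dot\vp_t\circ\Psi_t)=\Big(\ddot\vp_t-\frac12|d\dot\vp_t|^2_{\vp_t}\Big)\circ\Psi_t .
\end{equation}
Let $\Psi_\vp$ be the time one map of the path $t\vp$. Any other piecewise smooth path from $0$ to $\vp$ is homotopic to this one, so it gives a map in $\Psi_\vp\mc G$. For $k\geq1$, the maps $\vp\mapsto\Psi_\vp^{\pm1}$ are continuous from $C^{k+2}$ to $C^k$.

Let $A$ be smooth with $\int A\,d\nu=\bar S$. We study the equation
\begin{equation}\label{main}
S(\omega_\vp)\circ\Psi_\vp=A\circ g,\qquad \vp\in\mc H,\quad g\in\mc G .
\end{equation}
It says that the $\omega$-compatible complex structure $(\Psi_\vp\circ g^{-1})^*J$ has scalar curvature exactly $A$. In the toric case $A\circ g=A$, and \eqref{main} is Abreu's equation. We write
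$$
a=A-\bar S,\qquad \mc S(\vp)=S(\omega_\vp)\circ\Psi_\vp-\bar S .
$$
For $h\in\mf a$, the integral $\int\mc S(\vp)h\,d\nu$ is a Futaki invariant and does not depend on $\vp$.

\subsection{Geodesics and the functional $\mc F_A$}

By Chen \cite{C1}, any $\psi,\vp\in\mc H$ are joined by a weak geodesic $u\in C^1([0,1]\times X)$. It is the largest subgeodesic with these boundary values, and $|\dot u|\leq\|\vp-\psi\|_\infty$. It is also the $C^1$ limit of smooth paths $u^\ep$ in $\mc H$ from $\psi$ to $\vp$ that solve
\begin{equation}\label{epsgeo}
\Big(\ddot u^\ep-\frac12|d\dot u^\ep|^2_{u^\ep}\Big)\nu_{u^\ep}=\ep\nu .
\end{equation}
Set
$$
v_0(\psi,\vp)=\dot u_0\circ\Psi_\psi,\qquad v_1(\psi,\vp)=\dot u_1\circ\Psi_\vp=-v_0(\vp,\psi),\qquad v(\vp)=v_0(0,\vp).
$$
Darvas' distance is $d_1(\psi,\vp)=\|v_0(\psi,\vp)\|_{L^1(\nu)}$ (\cite{Da}). For $v\in L^1(\nu)$ define
$$
N_A(v)=\sup_{g\in\mc G}\int(a\circ g)v\,d\nu,\qquad
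\|v\|_T=\inf_{h\in\mf a}\|v+h\|_{L^1},\qquad
\|v\|_0=\inf_{c\in\mathbb R}\|v+c\|_{L^1}.
$$
These three functions are $\mc G$-invariant and Lipschitz on $L^1$. Put
$$
d_A(\psi,\vp)=N_A(v_0(\psi,\vp)),\qquad d_T(\psi,\vp)=\|v_0(\psi,\vp)\|_T .
$$
The first part of the next lemma is a form of the conservation law in \cite{Be} and \cite{Le}.

\begin{lemma}\label{conservation}
One may replace $v_0$ by $v_1$ in the definitions of $d_A$ and $d_T$. Both are Lipschitz in each variable for the sup norm, uniformly in the other variable.
\end{lemma}
\pf Let $\Psi_t$ be the Moser flow of $u^\ep$. By \eqref{moser} and \eqref{epsgeo},
$$\|\dot u^\ep_1\circ\Psi_1\circ\Psi_\psi-\dot u_0^\ep\circ\Psi_\psi\|_{L^1(\nu)}\leq\ep .$$
Since $\Psi_1\circ\Psi_\psi\in\Psi_\vp\mc G$, the first claim follows on letting $\ep\to0$.

Let $u'$ join $\psi'$ to $\vp$. By maximality, $|u_t-u'_t|\leq(1-t)\|\psi-\psi'\|_\infty$. Hence $|\dot u_1-\dot u_1'|\leq\|\psi-\psi'\|_\infty$. Computing with $v_1$ gives the Lipschitz bound in $\psi$. In the same way $\dot u_0$ is $1$-Lipschitz in $\vp$, which gives the other bound.\qed

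\begin{lemma}\label{continuity}
The maps $v_0$ and $v_1$ extend continuously to $\mc H^3\times\mc H^3$, with values in $C^0(X)$.
\end{lemma}
\pf It remains to see that $\dot u_0$ is locally Lipschitz in $\psi$ for the $C^2$ norm. Let $\psi,\psi'\in\mc H$ be close to a given point of $\mc H^3$, and put $\eta=C\|\psi-\psi'\|_{C^2}$. For a suitable $C$, the function $k=\psi+(\psi'-\psi)/\eta$ lies in $\mc H$ and is uniformly bounded, and we may assume $\eta<1$.

Let $u,u',w$ be the geodesics from $\psi,\psi',k$ to $\vp$. Then $(1-\eta)u+\eta w$ is a subgeodesic with the boundary values of $u'$. Therefore
$$\dot u_0'\geq(1-\eta)\dot u_0+\eta\dot w_0\geq\dot u_0-C'\eta .$$
Now exchange $\psi$ and $\psi'$.\qed

Let $\chi$ be a $T$-invariant K\"ahler form, and let $\bar\chi$ be the mean of its trace. The Mabuchi functional $\mc M$ and the functional $\mc J_\chi$ vanish at $0$ and have differentials
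$$
d\mc M_\vp(w)=-\int(S(\omega_\vp)-\bar S)w\,d\nu_\vp,\qquad
(d\mc J_\chi)_\vp(w)=\int(\tr_\vp\chi-\bar\chi)w\,d\nu_\vp .
$$
For the geodesic $u$ from $\psi$ to $\vp$ we have
\begin{equation}\label{convex}
\mc M(\vp)\geq\mc M(\psi)+d\mc M_\psi(\dot u_0),\qquad
\mc J_\chi(\vp)\geq\mc J_\chi(\psi)+(d\mc J_\chi)_\psi(\dot u_0).
\end{equation}
The first inequality combines the convexity theorem and the slope inequality of \cite{BB}. The second holds because the second derivative of $\mc J_\chi$ along \eqref{epsgeo} is at least $-\ep\bar\chi$.

The functional $\mc J_\omega\geq0$ is the difference of Aubin's two functionals. Put $\Ent(\vp)=\int\log(\nu_\vp/\nu)\,d\nu_\vp\geq0$. The following bounds are standard (see \cite{DR}, \cite{CC}):
\begin{equation}\label{standard}
C^{-1}\|v(\vp)\|_0-C\leq\mc J_\omega(\vp)\leq C\|v(\vp)\|_0+C,\qquad
|\mc M-\Ent|\leq C\mc J_\omega+C .
\end{equation}
Since $a$ has mean zero, we also have $|d_A(0,\vp)|\leq\|a\|_\infty\|v(\vp)\|_0$.

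\begin{defn}
Set $\mc F_A(\vp)=\mc M(\vp)+d_A(0,\vp)$. We call $\mc F_A$ \emph{coercive} if there are $\lambda,C>0$ with $\mc F_A(\vp)\geq\lambda\,d_T(0,\vp)-C$ on $\mc H$.
\end{defn}

\begin{lemma}\label{bounded}
If \eqref{main} has a solution, then $\mc F_A$ is bounded below.
\end{lemma}
\pf Suppose $\mc S(\psi)=a\circ g$. Then \eqref{convex} gives $\mc M(\vp)\geq\mc M(\psi)-d_A(\psi,\vp)$. Apply Lemma \ref{conservation}.\qed

For $h\in\mf a$, let $\sigma_t$ be the holomorphic flow of $\frac12\operatorname{grad}_\omega h$, and set
$$h\cdot\vp=\vp\circ\sigma_1+\int_0^1h\circ\sigma_t\,dt .$$
Then $\omega_{h\cdot\vp}=\sigma_1^*\omega_\vp$. The path $t\mapsto(th)\cdot\vp$ is a smooth geodesic with initial velocity $h\circ\Psi_\vp^{-1}$. If $u_t$ is a geodesic, so is $(th)\cdot u_t$, because it is the pull-back by the biholomorphism $(z,x)\mapsto(z,\sigma_zx)$, where $t=\operatorname{Re}z$. Hence
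\begin{equation}\label{orbit}
v(h\cdot\vp)=v(\vp)+h,\qquad
\mc F_A(h\cdot\vp)=\mc F_A(\vp)+\int(a-\mc S(0))h\,d\nu .
\end{equation}
In particular, if $\mc F_A$ is bounded below then
\begin{equation}\label{futaki}
\int(a-\mc S(0))h\,d\nu=0\qquad\text{for all }h\in\mf a .
\end{equation}

\section{Rearrangements of functions on $X$}\label{rearrangements}

In this section we approximate convex combinations of rearrangements of $a$ by single rearrangements, continuously in the coefficients. The method of permuting small cubes is Katok's \cite{Ka}. Let $\Sigma=\{\theta\in[0,1]^k:\sum\theta_i=1\}$.

\begin{lemma}\label{cubes}
Let $Y$ be a connected symplectic manifold of positive dimension and finite volume, with its Liouville probability measure. Let $b,b_1,\dots,b_k\in L^\infty(Y)$ have the same distribution. Let $\mc V\subset L^1(Y)$ be compact, and let $\ep>0$. Then there are compactly supported Hamiltonian isotopies $\gamma_1,\dots,\gamma_q$ and continuous functions $\tau_j:\Sigma\to[0,1]$ such that $g_\theta=\gamma_1(\tau_1(\theta))\circ\dots\circ\gamma_q(\tau_q(\theta))$ satisfies
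$$
\Big|\int_Y\Big(b\circ g_\theta-\sum_i\theta_ib_i\Big)v\Big|<\ep\qquad\text{for all }\theta\in\Sigma,\ v\in\mc V .
$$
\end{lemma}
\pf We may assume that $\mc V$ is finite and that all the functions are bounded by $1$. It suffices to obtain an error $O(\ep)$. Choose disjoint closed cubes $B_1,\dots,B_r$, with rational vertices in Darboux charts, whose complement has measure less than $\ep$. By a \emph{grid} we mean a subdivision of all the $B_s$ into cubes of one side length $1/D$, with $D$ sufficiently divisible. A permutation of the grid cubes acts on $Y$, up to null sets, by coordinate translations. It acts as the identity off the $B_s$.

\smallskip
\emph{Step 1.} Let $\pi$ be a measure preserving bijection equal to the identity off a set $E$. Call $(\pi,E)$ \emph{admissible} if, for each $\eta>0$, there are a compactly supported Hamiltonian isotopy $\gamma$ and a set $Z$ of measure less than $\eta$ such that
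$$
\gamma(1)=\pi\ \text{ off }Z,\qquad \gamma(t)=\mathrm{id}\ \text{ off }E\cup Z\ \text{ for all }t .
$$
If $(\pi,E)$ and $(\pi',E')$ are admissible, so are $(\pi'\pi,E\cup E')$ and $(\pi'\pi\pi'^{-1},\pi'E)$. To see this, use the isotopies $\gamma'(t)\gamma(t)$ and $\gamma'(1)\gamma(t)\gamma'(1)^{-1}$. Likewise we may conjugate by any compactly supported Hamiltonian diffeomorphism.

We claim that every transposition of two grid cubes is admissible, with $E$ their union. Suppose first that they share a face. Then $E=R\times Q'$, where $R$ is a rectangle made of two squares in a symplectic coordinate plane. There is a Hamiltonian isotopy supported inside $R$ whose time one map exchanges two slightly smaller squares by translations. Multiply its Hamiltonian by a cutoff on $Q'$ that equals $1$ on most of $Q'$. This proves the claim for adjacent cubes. By conjugation it holds for any two cubes in the same $B_s$.

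To link $B_1$ with $B_s$, recall that on a connected symplectic manifold every germ of a symplectomorphism extends to a compactly supported Hamiltonian diffeomorphism. Apply this in $Y\setminus C'$, where $C'$ is a small closed cube inside $B_1$. We get such a diffeomorphism that fixes $C'$ and maps a small cube $C\subset B_1\setminus C'$ onto a cube $C_s\subset B_s$ by a coordinate translation. We take these cubes with rational vertices, so that they are unions of grid cubes. Conjugating a transposition between $C'$ and $C$ gives one between $C'$ and $C_s$. Further conjugations prove the claim.

It follows that any permutation of a collection of grid cubes is admissible, with $E$ the union of that collection.

\smallskip
\emph{Step 2.} Choose a grid $\{Q_\alpha\}$ so fine that $b$, the $b_i$ and the $v\in\mc V$ are within $\ep$, in $L^1(\bigcup B_s)$, of their averages $b(\alpha)$, $b_i(\alpha)$, $v(\alpha)$ over the cubes. Decreasing rearrangement is a contraction in $L^1$, and $b^*=b_i^*$. So sorting the averages gives permutations $\pi_i$ with
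\begin{equation}\label{sort}
\sum_\alpha|Q_\alpha|\,|b(\pi_i\alpha)-b_i(\alpha)|=O(\ep).
\end{equation}
Subdivide each $Q_\alpha$ into $L$ equal cubes $Q_{\alpha,l}$, and put $E_l=\bigcup_\alpha Q_{\alpha,l}$. Let $\pi_{i,l}$ send $Q_{\alpha,l}$ to $Q_{\pi_i\alpha,l}$ and fix the complement of $E_l$. Let $\gamma_{i,l}$ be an isotopy given by Step 1 for $(\pi_{i,l},E_l)$ and $\eta$. Define
$$
\tau_{i,l}(\theta)=L\cdot\text{length}\Big(\Big[\frac{l-1}L,\frac lL\Big]\cap\Big[\sum_{j<i}\theta_j,\sum_{j\leq i}\theta_j\Big]\Big).
$$
Let $g_\theta$ be the product of the $\gamma_{i,l}(\tau_{i,l}(\theta))$ in a fixed order.

Say that $l$ has type $i$ if $\tau_{i,l}(\theta)=1$. In that case $\tau_{j,l}(\theta)=0$ for $j\neq i$. Fewer than $k$ indices $l$ have no type, and the number of type $i$ differs from $L\theta_i$ by at most $2$. Every factor of $g_\theta$ preserves measure. So, outside a set of measure $kL\eta$, we have $g_\theta=\pi_{i,l}$ on $E_l$ whenever $l$ has type $i$. Therefore
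$$
\int(b\circ g_\theta)v=\sum_i\theta_i\sum_\alpha|Q_\alpha|\,b(\pi_i\alpha)v(\alpha)+O(\ep+k/L+kL\eta).
$$
Choose $L$ large, then $\eta$ small, and use \eqref{sort}.\qed

\begin{prop}\label{mixing}
Let $g_1,\dots,g_k\in\mc G$, let $\mc V\subset C^0(X)$ be compact, and let $\ep>0$. There is a map $\theta\mapsto g_\theta$ from $\Sigma$ to the Hamiltonian diffeomorphisms in $\mc G$, continuous in the $C^\infty$ topology, such that
$$
\Big|\int\Big(a\circ g_\theta-\sum_i\theta_i\,a\circ g_i\Big)v\,d\nu\Big|<\ep\qquad\text{for all }\theta\in\Sigma,\ v\in\mc V .
$$
\end{prop}
\pf If $\dim T=n$, then $a\circ g=a$ for all $g$, and we take $g_\theta=\mathrm{id}$. Assume $\dim T<n$.

The regular values of $\mu$ have full measure for $\mu_*\nu$. Let $p\in\mu(X)$ be one. The fibre $\mu^{-1}(p)$ is connected \cite{At}. The points of $X$ with nontrivial stabilizer form finitely many proper invariant complex submanifolds. On each of these, $\mu$ is a submersion along $\mu^{-1}(p)$, because the action is locally free there. So they meet the fibre in real codimension at least two. The free part of the fibre, divided by $T$, is thus a connected symplectic manifold $Y_p$ of finite volume. The conditional measure of $\nu$ on the fibre descends to its Liouville probability measure.

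Each $g_i$ acts symplectically on $Y_p$, so Lemma \ref{cubes} applies to $b=a$ and $b_i=a\circ g_i$. Extend the resulting Hamiltonians to invariant functions on $X$. This gives a continuous family $g^p_\theta\in\mc G$ for which the average of $(a\circ g^p_\theta-\sum\theta_i\,a\circ g_i)v$ over $\mu^{-1}(p)$ is less than $\ep/2$ in absolute value. Since $\Sigma\times\mc V$ is compact, the same holds on all fibres over a neighbourhood $U_p$ of $p$.

Choose finitely many disjoint open sets $W_j\subset U_{p_j}$, and compact sets $K_j\subset W_j$ whose union has nearly full measure. Multiply the Hamiltonians defining $g_\theta^{p_j}$ by $\zeta_j\circ\mu$, where $\zeta_j$ is supported in $W_j$ and equals $1$ near $K_j$. The new diffeomorphisms preserve $\mu$, have disjoint supports, and are unchanged over $K_j$. Their product is the required $g_\theta$.\qed

When $T$ is trivial, Lemma \ref{cubes} with $k=1$ shows that $N_A(v)$ is the supremum of $\int bv\,d\nu$ over all $b$ distributed like $a$. By the Hardy--Littlewood inequality,
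\begin{equation}\label{HL}
N_A(v)=\int_0^1a^*v^*\,dx\qquad(T\text{ trivial}).
\end{equation}

\section{K-stability}

\subsection{Geodesic rays}

Let $\mc E^1$ be the space of invariant finite energy potentials. It is the $d_1$-completion of $\mc H$ \cite{Da}. We use the following facts from \cite{BBEGZ} and \cite{BDL1}.
\begin{itemize}
\item $\mc M$ extends to a lower semicontinuous functional on $\mc E^1$ that is convex along finite energy geodesics.
\item Each $\vp\in\mc E^1$ is a limit of $\vp_j\in\mc H$ with $\mc M(\vp_j)\to\mc M(\vp)$.
\item A $d_1$-bounded set on which $\mc M$ is bounded above is relatively compact.
\item Finite energy geodesics depend continuously on their endpoints.
\end{itemize}
For $\vp\in\mc E^1$, let $u$ be the geodesic from $0$ to $\vp$ and put $v(\vp)=\inf_{t>0}u_t/t$. This agrees with the earlier definition on $\mc H$, since $u$ is convex in $t$.

\begin{lemma}\label{L1}
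$\|v(\vp)-v(\vp')\|_{L^1}\leq d_1(\vp,\vp')$ on $\mc E^1$.
\end{lemma}
\pf The map $v$ is increasing and commutes with decreasing limits. On $\mc H$, the integral $\int v(\vp)\,d\nu$ equals the Monge--Amp\`ere energy of $\vp$, because that energy is affine along geodesics. By monotone convergence the same holds on $\mc E^1$. This gives equality in the lemma when $\vp'\leq\vp$. In general, the envelope $P$ of $\min(\vp,\vp')$ satisfies $d_1(\vp,\vp')=d_1(\vp,P)+d_1(P,\vp')$ (\cite{Da}), and the lemma follows.\qed

Thus $\mc F_A=\mc M+N_A\circ v$ extends to $\mc E^1$. It is lower semicontinuous, and it is convex along geodesics issuing from $0$. By a \emph{ray} we mean a finite energy geodesic ray $\ell$ with $\ell_0=0$. Put $\dot\ell=v(\ell_1)$ and $\mc M'(\ell)=\lim_{t\to\infty}\mc M(\ell_t)/t$. The slope of $\mc F_A$ along $\ell$ is
\begin{equation}
\mc L_A(\ell)=\mc M'(\ell)+N_A(\dot\ell).
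\end{equation}
In the toric case a ray is given by a convex function $u$ on $\Delta$, with $\dot\ell=-u\circ\mu$. Up to normalization, $\mc L_A$ is then Donaldson's functional $\int_{\partial\Delta}u-\int_\Delta Au$.

\subsection{Uniform K-stability}

The following notions correspond to those of \cite{CLS}.

\begin{defn}
The triple $(\omega,T,A)$ is \emph{strongly K-stable} if $\mc L_A(\ell)\geq0$ for all rays, with equality only when $\dot\ell\in\mf a$. It is \emph{uniformly K-stable} if there is $\lambda>0$ such that $\mc L_A(\ell)\geq\lambda\|\dot\ell\|_T$ for all rays.
\end{defn}

\begin{prop}\label{equivalence}
Strong K-stability, uniform K-stability and coercivity of $\mc F_A$ are equivalent.
\end{prop}
\pf A coercivity inequality extends to $\mc E^1$ by approximation. Taking slopes gives uniform stability, which implies strong stability.

For the remaining implication we use the usual compactness argument (cf.\ \cite{CC}). Assume strong stability. The rays $(\pm th)\cdot0$ give \eqref{futaki}. If $\mc F_A$ is not coercive, there are $\vp_j\in\mc H$ with $\mc F_A(\vp_j)\leq j^{-1}d_T(0,\vp_j)-j$. By \eqref{orbit} we may assume $d_T(0,\vp_j)=d_1(0,\vp_j)=:t_j$. By \eqref{standard}, $t_j\to\infty$.

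Let $u^j$ be the unit speed geodesic from $0$ to $\vp_j$. Convexity gives $\mc F_A(u^j_t)\leq t/j$ for $t\leq t_j$, and so $\mc M(u^j_t)\leq Ct$. A subsequence therefore converges to a ray $\ell$ with $\mc L_A(\ell)\leq0$. By Lemma \ref{L1}, $\|\dot\ell\|_T=1$. This is a contradiction.\qed

The same approximation, together with Lemma \ref{bounded}, shows that
\begin{equation}\label{semistable}
\text{if \eqref{main} has a solution, then }\mc L_A(\ell)\geq0\text{ for all rays }\ell .
\end{equation}
We can now state the two main theorems. They are proved in \S\ref{proofnec} and \S\ref{proofex}.

\begin{theorem}\label{necessity}
Suppose that \eqref{main} has a solution $\vp$ such that $T$ is a maximal torus in the group of Hamiltonian isometries of $\omega_\vp$. Then $(\omega,T,A)$ is uniformly K-stable.
\end{theorem}

\begin{theorem}\label{existence}
If $(\omega,T,A)$ is uniformly K-stable, then \eqref{main} has a smooth solution, and $g$ can be taken Hamiltonian.
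\end{theorem}

Maximality cannot be dropped from Theorem \ref{necessity}, as the round sphere with trivial $T$ shows. It excludes no metric, since each metric is invariant under a maximal torus of its own Hamiltonian isometry group. It is automatic in the following situation.

\begin{corollary}\label{iff}
Let $T$ be a maximal compact torus in the reduced automorphism group of $X$. Then \eqref{main} is solvable if and only if $(\omega,T,A)$ is uniformly K-stable.
\end{corollary}

Theorem \ref{intro} follows from Corollary \ref{iff} and \eqref{HL}.

\subsection{Test configurations}

Let $[\omega]=2\pi c_1(L)$, and let $T$ be trivial. A normal ample test configuration $\mc X$ for $(X,L)$ has a non-Archimedean Mabuchi invariant $M^{\rm NA}(\mc X)$ and a Duistermaat--Heckman measure \cite{BHJ}. The former equals the Donaldson--Futaki invariant when the central fibre is reduced. Let $w_{\mc X}$ be the decreasing function on $(0,1)$ whose distribution is the Duistermaat--Heckman measure.

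\begin{prop}\label{algebraic}
Let $b\in L^\infty(0,1)$ and $\lambda\geq0$. The inequality $\mc M'(\ell)+\int_0^1b\,\dot\ell^{\,*}\geq\lambda\|\dot\ell\|_0$ holds for all rays if and only if
$$
M^{\rm NA}(\mc X)+\int_0^1b\,w_{\mc X}\,dx\geq\lambda\inf_c\int_0^1|w_{\mc X}-c|\,dx
$$
for all normal ample test configurations. Taking $b=a^*$ gives an algebraic form of uniform K-stability.
\end{prop}
\pf The ray $\ell$ of a test configuration has $\mc M'(\ell)=M^{\rm NA}(\mc X)$ by \cite{Li}, and $\dot\ell^{\,*}=w_{\mc X}$ by \cite{Hi}. This gives one direction.

Conversely, let $\ell$ be a ray with $\mc M'(\ell)<\infty$. By \cite{Li}, it is the maximal ray of a non-Archimedean metric $\phi$ of finite energy, and $M^{\rm NA}(\phi)\leq\mc M'(\ell)$. By the entropy regularization theorem of \cite{Tr}, $\phi$ is a strong limit of test configurations $\mc X_j$ with $M^{\rm NA}(\mc X_j)\to M^{\rm NA}(\phi)$. Strong convergence implies that their rays satisfy $d_1(\ell^j_1,\ell_1)\to0$ (\cite{BBJ}, \cite{Re}). By Lemma \ref{L1}, $w_{\mc X_j}\to\dot\ell^{\,*}$ in $L^1$. So the inequality passes to the limit.\qed

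\subsection{Consequences of the main theorems}\label{consequences}

In this subsection $T$ is trivial and $X$ is arbitrary. Let $b\neq0$ be a bounded decreasing function on $(0,1)$ with mean zero. Then $G(x)=\int_0^xb$ is concave and positive on $(0,1)$, so $G(x)\geq c_b\min(x,1-x)$ for some $c_b>0$. Integration by parts gives
\begin{equation}\label{norm}
\int_0^1b\,v^*dx=\int_0^1G\,(-dv^*)\geq c_b\int_0^1\min(x,1-x)\,(-dv^*)=c_b\|v\|_0 .
\end{equation}

\begin{theorem}\label{threshold}
Let $a\neq0$ be a smooth function with mean zero, and put
$$
t_a=\max\Big\{0,\ \sup_{\|\dot\ell\|_0\neq0}\frac{-\mc M'(\ell)}{\int_0^1a^*\dot\ell^{\,*}dx}\Big\}.
$$
Then $t_a<\infty$. Equation \eqref{main} with $A=\bar S+ta$ is solvable for $t>t_a$, and it is not solvable for $0\leq t<t_a$. In particular, every nonconstant function with mean $\bar S$ occurs if and only if $\mc M'\geq0$ on all rays.
\end{theorem}
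\pf By \eqref{standard}, $\mc M'(\ell)\geq-C\|\dot\ell\|_0$. With \eqref{norm} this gives $t_a<\infty$. For $t>t_a$, formulas \eqref{HL} and \eqref{norm} give $\mc L_A(\ell)\geq(t-t_a)c_{a^*}\|\dot\ell\|_0$, so Theorem \ref{existence} applies. For $0\leq t<t_a$ use \eqref{semistable}.\qed

\begin{corollary}\label{KWcor}
Suppose that $[\omega]$ contains a cscK metric.
\begin{enumerate}
\item Equation \eqref{main} is solvable for every smooth $A$ with mean $\bar S$.
\item A smooth function $f$ has the form $S(\omega')\circ\Phi$, with $\omega'$ K\"ahler in a positive multiple of $[\omega]$ and $\Phi$ a diffeomorphism isotopic to the identity, if and only if
\begin{itemize}
\item $f$ is positive somewhere, when $\bar S>0$;
\item $f$ changes sign or vanishes identically, when $\bar S=0$;
\item $f$ is negative somewhere, when $\bar S<0$.
\end{itemize}
\end{enumerate}
\end{corollary}
\pf By \eqref{semistable} with $A=\bar S$, we have $\mc M'\geq0$. So Theorem \ref{threshold} gives (1).

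The conditions in (2) are necessary by integration. A constant $f$ is obtained by scaling the cscK metric. Otherwise, scale $\omega$ so that $\min f<\bar S<\max f$. Then $f$ has mean $\bar S$ for some smooth positive probability measure. By Moser's theorem on volume forms, $\int f\circ\Phi_0\,d\nu=\bar S$ for some $\Phi_0$ isotopic to the identity. Apply (1) to $f\circ\Phi_0$.\qed

\begin{theorem}\label{kirwan}
The closure in $C^0[0,1]$ of $\{\mc S(\vp)^*:\vp\in\mc H\}$ is the set of continuous decreasing functions $b$ with mean zero such that
$$
\mc M'(\ell)+\int_0^1b\,\dot\ell^{\,*}dx\geq0\qquad\text{for all rays }\ell .
$$
In particular this closure is convex.
\end{theorem}
\pf Each $\mc S(\vp)^*$ is continuous because $X$ is connected. One inclusion now follows from \eqref{semistable} and \eqref{HL}.

Conversely, let $b$ satisfy the inequalities, and put $b_\ep(x)=b(x)+\ep(\frac12-x)$. Choose a continuous $U:X\to[0,1]$ with uniform distribution, for instance a Morse function composed with its own distribution function. Let $a$ be smooth with mean zero and $\|a-b_\ep\circ U\|_\infty\leq\eta$. Then $\|a^*-b_\ep\|_\infty\leq\eta$. By \eqref{norm},
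$$\mc L_{\bar S+a}(\ell)\geq(c\ep-\eta)\|\dot\ell\|_0$$
with an absolute constant $c>0$. For $\eta<c\ep$, Theorem \ref{existence} gives $\vp$ with $\mc S(\vp)^*=a^*$. Let $\ep\to0$.\qed

\section{Proof of Theorem \ref{necessity}}\label{proofnec}

Let $(\psi,g)$ be the given solution. Replace $(\omega,A)$ by $(\omega_\psi,A\circ g\circ\Psi_\psi^{-1})$. This conjugates $\mc G$ and leaves the two-point functions $d_A$ and $d_T$ unchanged. By Lemma \ref{conservation} it does not affect coercivity. So we assume $S(\omega)=A$.

Let $\mathbb L$ be the real part of the Lichnerowicz operator of $\omega$. It is elliptic and self-adjoint, and its kernel consists of the Killing potentials. Since $T$ is maximal, its kernel on invariant functions is $\mf a$. Let $\Pi$ be the $L^2(\nu)$ projection onto $\mf a^\perp$. Fix $p>2n$ and put
$$
\mc B_r=\{\psi\in W^{4,p}\cap\mf a^\perp:\|\psi\|_{W^{4,p}}\leq r\}.
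$$
For small $r$ this is a compact convex subset of $\mc H^3$. We give it the $C^3$ topology, which agrees on it with the weak topology of $W^{4,p}$.

\begin{lemma}\label{local}
There are $r,\delta>0$ with the following property. Let $B$ be any continuous map from $\mc B_r$ to a finite dimensional space of smooth functions in $\mf a^\perp$, with $\|B(\psi)\|_\infty\leq\delta$. Then some smooth $\psi\in\mc B_r$ satisfies $\mc S(\psi)=a+B(\psi)$.
\end{lemma}
\pf The linearization of $S(\omega_\psi)$ at $0$ is $-\mathbb L\psi+\frac12\langle dA,d\psi\rangle$. Since $A$ is smooth, we have, uniformly on $X$,
$$A\circ\Psi_\psi^{-1}=A+\tfrac12\langle dA,d\psi\rangle+O(\|\psi\|_{C^3}^2).$$
Hence
$$
S(\omega_\psi)-A\circ\Psi_\psi^{-1}=-\mathbb L\psi+Q(\psi),\qquad\|Q(\psi)\|_{L^p}\leq C\|\psi\|^2_{W^{4,p}} .
$$
Consider the map
$$
\psi\longmapsto\mathbb L^{-1}\Pi\big(Q(\psi)-B(\psi)\circ\Psi_\psi^{-1}\big).
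$$
Its values have $W^{4,p}$ norm at most $C(r^2+\delta)$, with $C$ independent of $B$. Choose $r$ small and then $\delta$ small, so that it preserves $\mc B_r$.

The scalar curvature is affine in the fourth derivatives of $\psi$, with coefficients depending on derivatives of order at most three. So $Q$ is continuous from $\mc B_r$ to the weak topology of $L^p$, and our map is continuous on $\mc B_r$. By Schauder's theorem it has a fixed point $\psi$. At this point
$$
h:=S(\omega_\psi)-(A+B(\psi))\circ\Psi_\psi^{-1}\in\mf a .
$$
The Futaki invariant is constant on $W^{4,p}$ potentials, by density. So $h\circ\Psi_\psi=\mc S(\psi)-a-B(\psi)$ is orthogonal to $\mf a$, and in particular $\int(h\circ\Psi_\psi)h\,d\nu=0$. If $r$ is small, then $\Psi_\psi$ is close to the identity, and this forces $h=0$.

It remains to prove smoothness. Write $\omega_\psi^n=e^F\omega^n$. Then $F\in W^{2,p}$ and
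$$\Delta_\psi F=\tr_\psi\Ric(\omega)-(A+B(\psi))\circ\Psi_\psi^{-1}.$$
Schauder theory for these two equations gives, for $k\geq1$,
\begin{equation}\label{bootstrap}
\psi\in C^{k+2,\alpha}\ \Rightarrow\ \Psi_\psi^{-1}\in C^k\ \Rightarrow\ F\in C^{k+1,\alpha}\ \Rightarrow\ \psi\in C^{k+3,\alpha}.
\end{equation}
Since $W^{4,p}\subset C^{3,\alpha}$ for some $\alpha>0$, the function $\psi$ is smooth.\qed

\noindent{\bf Proof of Theorem \ref{necessity}.} Fix $\vp\in\mc H$. By duality and smoothing,
$$
\delta\|v\|_T=\sup\Big\{-\int Bv\,d\nu:\ B\in C^\infty\cap\mf a^\perp,\ \|B\|_\infty\leq\delta\Big\}.
$$
By Lemma \ref{continuity}, $\psi\mapsto v_0(\psi,\vp)$ is continuous on the compact set $\mc B_r$. A finite partition of unity therefore gives a map $B$ as in Lemma \ref{local} with
$$
-\int B(\psi)\,v_0(\psi,\vp)\,d\nu\geq\delta\|v_0(\psi,\vp)\|_T-1\qquad\text{for all }\psi\in\mc B_r .
$$
Let $\psi$ be the solution given by that lemma. By \eqref{convex},
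\begin{align*}
\mc M(\vp)&\geq\mc M(\psi)-\int(a+B(\psi))\,v_0(\psi,\vp)\,d\nu\\
&\geq\mc M(\psi)-d_A(\psi,\vp)+\delta\,d_T(\psi,\vp)-1 .
\end{align*}
The potential $\psi$ depends on $\vp$, but it lies in the fixed set $\mc B_r$. There $\mc M$ and the sup norm are bounded. Lemma \ref{conservation} now gives $\mc F_A(\vp)\geq\delta\,d_T(0,\vp)-C$, with $C$ independent of $\vp$. We conclude by Proposition \ref{equivalence}.\qed

\section{Proof of Theorem \ref{existence}}\label{proofex}

By Proposition \ref{equivalence}, $\mc F_A$ is coercive. In particular \eqref{futaki} holds. We use the following a priori estimate.

\begin{theorem}[Chen--Cheng \cite{CC}]\label{CCthm}
Let $\vp$ be a smooth K\"ahler potential with $\int\vp\,d\nu=0$, and suppose that
$$
\omega_\vp^n=e^F\omega^n,\qquad\Delta_\vp F=-f+\tr_\vp\eta,
$$
where $f$ is a smooth function and $\eta$ is a smooth closed real $(1,1)$-form. For each $p<\infty$, the norms $\|\vp\|_{W^{4,p}}$ and $\|F\|_{W^{2,p}}$ are bounded in terms of $(X,\omega)$, $p$, $\|f\|_\infty$, $\|\eta\|_\infty$ and an upper bound for $\Ent(\vp)$.
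\end{theorem}

In particular $\omega_\vp$ is uniformly equivalent to $\omega$. It is essential for us that no derivative of $f$ enters this estimate.

\subsection{The entropy bound}

Solve $\Delta_0f_0=S(\omega)-\bar S$ and put $\chi=K\omega+i\partial\bar\partial f_0$. Then
\begin{equation}\label{chi}
\tr_\omega\chi-\bar\chi=S(\omega)-\bar S,\qquad
\mc J_\chi(\vp)=K\mc J_\omega(\vp)+\int f_0\,(d\nu_\vp-d\nu).
\end{equation}
By \eqref{standard} we can fix $K\geq1$ so large that $\chi$ is K\"ahler and
\begin{equation}\label{large}
\mc M(\vp)+\mc J_\chi(\vp)-|d_A(0,\vp)|\geq\mc J_\omega(\vp)-C .
\end{equation}
Following the idea of Chen's continuity path \cite{C2}, consider the equations
\begin{equation}\label{path}
S(\omega_\vp)-\bar S=\tau\,a\circ g\circ\Psi_\vp^{-1}+\kappa(\tr_\vp\chi-\bar\chi).
\end{equation}
Here $(\tau,\kappa)$ runs over the connected set
$$\Gamma=([0,1]\times\{1\})\cup(\{1\}\times(0,1]).$$

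\begin{lemma}\label{entropy}
There is a constant $E\geq0$ with the following property. Suppose that $\vp\in\mc H$ and $g\in\mc G$ solve \eqref{path} for some $(\tau,\kappa)\in\Gamma$, and that
\begin{equation}\label{aligned}
\int(a\circ g)\,v_1(0,\vp)\,d\nu\geq N_A(v_1(0,\vp))-1 .
\end{equation}
Then $\Ent(\vp)\leq E$.
\end{lemma}
\pf Apply \eqref{convex} to the geodesic from $\vp$ to $0$. By \eqref{path},
$$
0\geq\mc M(\vp)+\kappa\mc J_\chi(\vp)+\tau\int(a\circ g)\,v_1(0,\vp)\,d\nu .
$$
With \eqref{aligned} and Lemma \ref{conservation}, this gives
\begin{equation}\label{energy}
\mc M(\vp)+\kappa\mc J_\chi(\vp)+\tau\,d_A(0,\vp)\leq1 .
\end{equation}
By \eqref{standard} and \eqref{energy}, it suffices to bound $\mc J_\omega(\vp)$. For $\kappa=1$ this follows from \eqref{large}.

Let $\tau=1$ and $0<\kappa\leq1$. Since $\mc J_\chi$ is bounded below, \eqref{energy} bounds $\mc F_A(\vp)$ above. Coercivity gives $\|v(\vp)\|_T\leq C$. By \eqref{orbit}, there is $h\in\mf a$ with $\|v(h\cdot\vp)\|_{L^1}\leq C$. Hence $\mc J_\chi(h\cdot\vp)\leq C$.

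Integrate \eqref{path} against $h\circ\Psi_\vp^{-1}$. By \eqref{futaki},
$$
\kappa\,(d\mc J_\chi)_\vp(h\circ\Psi_\vp^{-1})=\int(\mc S(\vp)-a\circ g)h\,d\nu=0 .
$$
As $\kappa>0$, inequality \eqref{convex} along $t\mapsto(th)\cdot\vp$ gives $\mc J_\chi(\vp)\leq\mc J_\chi(h\cdot\vp)\leq C$. By \eqref{chi}, $\mc J_\omega(\vp)$ is bounded independently of $\kappa$.\qed

\subsection{Choice of the rearrangement}

Normalize potentials by $\int\vp\,d\nu=0$. Equation \eqref{path} has the form required in Theorem \ref{CCthm}, with
\begin{equation}\label{data}
\eta=\Ric(\omega)-\kappa\chi,\qquad f=\bar S-\kappa\bar\chi+\tau\,a\circ g\circ\Psi_\vp^{-1}.
\end{equation}
The sup norms of these data are bounded independently of $g$, $\tau$ and $\kappa$. So one compact set $\mc K\subset\mc H^3$, bounded in $C^{3,\alpha}$, contains every smooth solution of \eqref{path} with $\Ent(\vp)\leq E+1$, for all $g\in\mc G$ and all $(\tau,\kappa)\in\Gamma$.

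\begin{lemma}\label{selection}
There is a continuous map $\vp\mapsto g[\vp]$ from $\mc H^3$ into a $C^\infty$-compact set of Hamiltonian diffeomorphisms in $\mc G$, such that \eqref{aligned} holds with $g=g[\vp]$ for all $\vp\in\mc K$.
\end{lemma}
\pf For $g\in\mc G$, let $U_g$ be the set of $\vp\in\mc H^3$ with
$$\int(a\circ g)\,v_1(0,\vp)\,d\nu>N_A(v_1(0,\vp))-\tfrac12 .$$
By Lemma \ref{continuity} these sets are open, and they cover $\mc H^3$. Choose $g_1,\dots,g_k$ with $\mc K\subset\bigcup U_{g_i}$. Let $\theta:\mc H^3\to\Sigma$ be a partition of unity subordinate to the sets $U_{g_i}\cup(\mc H^3\setminus\mc K)$. Apply Proposition \ref{mixing} with $\mc V=\{v_1(0,\vp):\vp\in\mc K\}$ and $\ep=\frac12$. Put $g[\vp]=g_{\theta(\vp)}$.\qed

\subsection{The degree}

Let $\mc Y$ be the Banach space of invariant functions $F\in C^{3,\alpha}$ with $\int F\,d\nu=0$. By Yau's theorem \cite{Y} and Schauder theory, each $F\in\mc Y$ determines a normalized potential $\vp=\vp(F)\in C^{5,\alpha}$ with $\omega_\vp^n=e^{F+c}\omega^n$, where $c$ is a constant. The map $F\mapsto\vp(F)$ is smooth and has invertible derivative. It takes bounded sets to bounded sets of uniformly positive metrics.

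Define $P_{\tau,\kappa}(F)\in\mc Y$ by
$$
\Delta_\vp P_{\tau,\kappa}(F)=-f+\tr_\vp\eta ,
$$
where $\vp=\vp(F)$, and $f,\eta$ are given by \eqref{data} with $g=g[\vp]$. The right side has mean zero for $\nu_\vp$. It depends continuously on $(\tau,\kappa,F)$ in $C^3$, and it is bounded in $C^3$ when $F$ is bounded. So $P$ is continuous and takes bounded sets to bounded subsets of $C^{4,\alpha}$. Thus it is a homotopy of compact maps.

The fixed points of $P_{\tau,\kappa}$ are exactly the solutions of \eqref{path} with $g=g[\vp]$. They are smooth by \eqref{bootstrap}.

Consider a fixed point with $\Ent(\vp)\leq E+1$. Then $\vp\in\mc K$, so Lemmas \ref{selection} and \ref{entropy} improve the bound to $\Ent(\vp)\leq E$. The functions $a\circ g[\vp]$ lie in a compact subset of $C^\infty$. So \eqref{bootstrap} bounds all derivatives of $\vp$, uniformly over $\Gamma$. In particular $\|F\|_{C^{3,\alpha}}\leq R$ for a constant $R$. It follows that there is no fixed point on the boundary of the bounded open set
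$$
\Omega=\{F\in\mc Y:\ \Ent(\vp(F))<E+1,\ \|F\|_{C^{3,\alpha}}<R+1\}.
$$
The Leray--Schauder degree $\deg(I-P_{\tau,\kappa},\Omega,0)$ is therefore constant on $\Gamma$.

We compute it at $(\tau,\kappa)=(0,1)$. There \eqref{path} is the $\chi$-twisted cscK equation. By \eqref{chi}, $\vp=0$ is a solution. It is the only one, since twisted cscK metrics are unique when the twisting form is K\"ahler \cite{BB}. The map $P_{0,1}$ is smooth, and
$$
\Delta_\vp(F-P_{0,1}(F))=-(S(\omega_\vp)-\bar S)+\tr_\vp\chi-\bar\chi .
$$
The linearization of the right side at $\vp=0$ is the Hessian of $\mc M+\mc J_\chi$. Its quadratic form is
$$
w\longmapsto\int\big(|\bar\partial\nabla^{1,0}w|^2+|\nabla^{1,0}w|_\chi^2\big)\,d\nu ,
$$
which is positive for nonconstant $w$. So $I-DP_{0,1}(0)$ is injective, and the degree is $\pm1$.

Consequently $P_{1,\kappa}$ has a fixed point in $\Omega$ for every $\kappa\in(0,1]$. The corresponding potentials lie in $\mc K$ and are bounded in every $C^k$. Along a sequence $\kappa\to0$ they converge smoothly to some $\vp\in\mc H$. Passing to the limit in \eqref{path} gives
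$$
S(\omega_\vp)\circ\Psi_\vp=A\circ g[\vp].
$$
This proves Theorem \ref{existence}.\qed

\begin{thebibliography}{99}\small
\bibitem{Ab} M. Abreu, K\"ahler geometry of toric varieties and extremal metrics, Internat. J. Math. 9 (1998).
\bibitem{AJL} V. Apostolov, S. Jubert, A. Lahdili, Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki metrics, Geom. Topol. 27 (2023).
\bibitem{At} M. Atiyah, Convexity and commuting Hamiltonians, Bull. London Math. Soc. 14 (1982).
\bibitem{BB} R. Berman, B. Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, J. Amer. Math. Soc. 30 (2017).
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties, J. Reine Angew. Math. 751 (2019).
\bibitem{BBJ} R. Berman, S. Boucksom, M. Jonsson, A variational approach to the Yau--Tian--Donaldson conjecture, J. Amer. Math. Soc. 34 (2021).
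\bibitem{BDL1} R. Berman, T. Darvas, C. H. Lu, Convexity of the extended K-energy and the large time behavior of the weak Calabi flow, Geom. Topol. 21 (2017).
\bibitem{BDL2} R. Berman, T. Darvas, C. H. Lu, Regularity of weak minimizers of the K-energy and applications to properness and K-stability, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{Be} B. Berndtsson, Probability measures related to geodesics in the space of K\"ahler metrics, arXiv:0907.1806.
\bibitem{BFR} A. Bloch, H. Flaschka, T. Ratiu, A Schur--Horn--Kostant convexity theorem for the diffeomorphism group of the annulus, Invent. Math. 113 (1993).
\bibitem{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs, Ann. Inst. Fourier 67 (2017).
\bibitem{BJ} S. Boucksom, M. Jonsson, On the Yau--Tian--Donaldson conjecture for weighted cscK metrics, preprint, 2025.
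\bibitem{CLS} B. Chen, A.-M. Li, L. Sheng, Uniform K-stability for extremal metrics on toric varieties, arXiv:1109.5228.
\bibitem{C1} X. X. Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000).
\bibitem{C2} X. X. Chen, On the existence of constant scalar curvature K\"ahler metric: a new perspective, Ann. Math. Qu\'e. 42 (2018).
\bibitem{CC} X. X. Chen, J. Cheng, On the constant scalar curvature K\"ahler metrics (I), (II), J. Amer. Math. Soc. 34 (2021).
\bibitem{Da} T. Darvas, The Mabuchi geometry of finite energy classes, Adv. Math. 285 (2015).
\bibitem{DR} T. Darvas, Y. Rubinstein, Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics, J. Amer. Math. Soc. 30 (2017).
\bibitem{DZ} T. Darvas, K. Zhang, A YTD correspondence for constant scalar curvature metrics, preprint, 2025.
\bibitem{DJL} E. Di Nezza, S. Jubert, A. Lahdili, Weighted cscK metrics (I), (II), 2024--2025.
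\bibitem{D1} S. K. Donaldson, Remarks on gauge theory, complex geometry and 4-manifold topology, in Fields Medallists' Lectures, World Scientific, 1997.
\bibitem{D2} S. K. Donaldson, Scalar curvature and stability of toric varieties, J. Differential Geom. 62 (2002).
\bibitem{D3} S. K. Donaldson, Lower bounds on the Calabi functional, J. Differential Geom. 70 (2005).
\bibitem{Fu} A. Fujiki, Moduli space of polarized algebraic manifolds and K\"ahler metrics, Sugaku Expositions 5 (1992).
\bibitem{He} W. He, On Calabi's extremal metric and properness, Trans. Amer. Math. Soc. 372 (2019).
\bibitem{Hi} T. Hisamoto, On the limit of spectral measures associated to a test configuration of a polarized K\"ahler manifold, J. Reine Angew. Math. 713 (2016).
\bibitem{Ka} A. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, Math. USSR Izv. 7 (1973).
\bibitem{KW} J. Kazdan, F. Warner, Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures, Ann. of Math. 101 (1975).
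\bibitem{Ki} F. Kirwan, Convexity properties of the moment mapping III, Invent. Math. 77 (1984).
\bibitem{Le} L. Lempert, The principle of least action in the space of K\"ahler potentials, Math. Res. Lett. 29 (2022).
\bibitem{LLS} A.-M. Li, Z. Lian, L. Sheng, Extremal metrics on toric manifolds and homogeneous toric bundles, preprint, 2021.
\bibitem{Li} C. Li, Geodesic rays and stability in the cscK problem, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{LW} H. Li, B. Wang, Calabi-energy sublevels, K-stability and Calabi flow, arXiv:2611.14189.
\bibitem{Liu} J. Liu, Disproof of the Yau--Tian--Donaldson conjecture, arXiv:2608.19301.
\bibitem{Re} R. Reboulet, The space of finite-energy metrics over a degeneration of complex manifolds, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{Sh} Z. Sha, Positive scalar curvature K\"ahler metrics and shifted K-stability, arXiv:2608.20030.
\bibitem{Tr} A. Trusiani, A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
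\bibitem{Xia} M. Xia, On sharp lower bounds for Calabi-type functionals and destabilizing properties of gradient flows, Anal. PDE 14 (2021).
\bibitem{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).
\end{thebibliography}

\end{document}
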